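\documentclass[11pt]{amsart}
\usepackage{amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newcommand{\R}{\mathbf R}
\newcommand{\e}{\epsilon}
\newcommand{\Cn}{\mathcal C}
\newcommand{\mm}{\mathfrak m}
\newcommand{\E}{\mathbb E}
\newcommand{\av}[1]{\big\langle #1\big\rangle}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}

\title[Mass concentration at the log-log scale in 1d]
{Mass concentration at the log-log scale for the quintic nonlinear Schr\"odinger equation in 1d}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $u$ be a solution of the focusing quintic nonlinear Schr\"odinger equation on $\R$ that blows up at a finite time $T$, and let $\lambda(t)^2=2\pi(T-t)/\log|\log(T-t)|$. For arbitrary $L^2$ data, with no symmetry and no bound on the mass, we prove that the mass of the ground state $Q$ concentrates at the scale $\lambda(t)$ along a sequence of times. For $H^1$ data we prove that $\limsup_{t\uparrow T}\lambda(t)\|u_x(t)\|_{L^2}\ge\|Q'\|_{L^2}$. The scale and the constants are optimal. The main tool is a virial identity in mass coordinates, which reduces the problem to a linear differential inequality.
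\end{abstract}
\maketitle

\section{Introduction}

We study the singularities of the focusing quintic nonlinear Schr\"odinger equation
\begin{equation}\label{nls}
iu_t+u_{xx}+|u|^4u=0,\qquad u(0)=u_0\in L^2(\R).
\end{equation}
There is a unique maximal solution $u\in C([0,T);L^2)\cap L^6_{loc}([0,T);L^6)$, and its mass $M=\|u(t)\|_2^2$ is conserved \cite{caz}. If $u_0\in H^\sigma$ with $0<\sigma\le1$, then $u$ stays in $H^\sigma$ on $[0,T)$. For $\sigma=1$ the energy $E(u)=\frac12\|u_x\|_2^2-\frac16\|u\|_6^6$ is conserved too. We say that $u$ blows up if $T<\infty$.

The ground state $Q(x)=3^{1/4}(\cosh 2x)^{-1/2}$ satisfies
\[
M_Q:=\|Q\|_2^2=\tfrac{\sqrt3\,\pi}{2},\qquad \|Q\|_6^6=3\|Q'\|_2^2=\tfrac32M_Q .
\]
It is the optimizer in the Gagliardo--Nirenberg inequality \cite{w}
\begin{equation}\label{gn}
\|f\|_6^6\le 3M_Q^{-2}\|f\|_2^4\|f'\|_2^2 .
\end{equation}
In particular, a nonzero $f\in H^1$ with $\|f\|_2^2\le M_Q$ and $E(f)\le0$ equals $Q$ up to translation, phase and $L^2$-scaling.

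Concentration is measured by
\[
\Cn(f,R)=\sup_{z\in\R}\int_{|x-z|<R}|f|^2dx .
\]
That $H^1$ blow-up solutions concentrate the mass of the ground state goes back to Merle and Tsutsumi \cite{mt} and Nawa \cite{n}. Below the energy space, Colliander, Raynor, Sulem and Wright \cite{crsw} treated radial solutions in 2d, and Tzirakis proved the following result for \eqref{nls}.

\begin{theorem}[Tzirakis \cite{tz}]
Let $\frac{10}{11}<\sigma<1$, $u_0\in H^\sigma$ and $T<\infty$. Then, with $\gamma(t)\to\infty$ arbitrarily slowly,
\[
\limsup_{t\uparrow T}\Cn\big(u(t),\gamma(t)(T-t)^{\sigma/2}\big)\ge M_Q .
\]
\end{theorem}

For $L^2$ data, concentration of a positive amount of mass at the parabolic scale $\sqrt{T-t}$ is due to Bourgain \cite{bo} in 2d; see \cite{ke,bv} for 1d. Dodson's scattering theorem \cite{do} raises this amount to $M_Q$, by the argument of \cite{ke,ktv}. Recently Kwak and Kwon went below the parabolic scale in every dimension. For large solutions of \eqref{nls} theirs is the best result known to us.

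\begin{theorem}[Kwak and Kwon \cite{kk}]
If $u_0\in L^2$ and $T<\infty$, then $\limsup_{t\uparrow T}\Cn(u(t),c\sqrt{T-t})\ge M_Q$ for every $c>0$.
\end{theorem}

The window cannot be made smaller than
\[
\lambda(t)=\Big(\frac{2\pi(T-t)}{\log|\log(T-t)|}\Big)^{1/2}.
\]
This scale was predicted in \cite{fr,lpss} and first realized by Perelman \cite{pe}. Merle and Rapha\"el \cite{mr1,mr2} proved that every $H^1$ solution with negative energy and mass slightly above $M_Q$ blows up, with
\begin{equation}\label{loglog}
\lambda(t)\|u_x(t)\|_2\to\|Q'\|_2,\qquad
u(t)-\frac{e^{i\theta(t)}}{\lambda(t)^{1/2}}Q\Big(\frac{\cdot-x(t)}{\lambda(t)}\Big)\ \text{ convergent in }L^2
\end{equation}
for suitable $\theta(t)$ and $x(t)$. We show that every blow-up solution reaches this scale. Put
\[
\mm(R)=\limsup_{t\uparrow T}\Cn\big(u(t),R\lambda(t)\big).
\]

\begin{theorem}\label{main}
Let $u_0\in L^2(\R)$ and $T<\infty$. Then
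\begin{equation}\label{conc}
\mm(R)\ge\int_{-R}^RQ^2dx
\end{equation}
for all sufficiently large $R$. More precisely, either \eqref{conc} holds for every $R>0$, or $\mm(R)>M_Q$ for all large $R$. In particular, whenever $\gamma(t)\to\infty$,
\[
\limsup_{t\uparrow T}\Cn\Big(u(t),\gamma(t)\sqrt{\tfrac{T-t}{\log|\log(T-t)|}}\,\Big)\ge M_Q .
\]
\end{theorem}

The same method gives the exact constant in the blow-up rate.

\begin{theorem}\label{rate}
Let $u_0\in L^2(\R)$ and $T<\infty$. For every $L>0$,
\begin{equation}\label{rate6}
\limsup_{t\uparrow T}\frac1L\int_t^{t+L\lambda(t)^2}\|u(t')\|_6^6\,dt'\ge\|Q\|_6^6 .
\end{equation}
If $u_0\in H^1$, then
\begin{equation}\label{rate1}
\liminf_{t\uparrow T}\ \frac{\sup_{t'\le t}(T-t')\|u_x(t')\|_2^2}{\log|\log(T-t)|}\ge\frac{\|Q'\|_2^2}{2\pi},
\end{equation}
and hence $\limsup_{t\uparrow T}\lambda(t)\|u_x(t)\|_2\ge\|Q'\|_2$.
\end{theorem}

\noindent{\bf Remark 1.} The solutions \eqref{loglog} give equality in \eqref{conc} for every $R$, and in \eqref{rate6} and \eqref{rate1}. So none of the constants can be improved, and $\gamma$ cannot be taken bounded.

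\medskip
\noindent{\bf Remark 2.} The closest earlier work is \cite{kk}. For \emph{radial} solutions in dimensions $d\ge2$, Kwak and Kwon prove the analogue of \eqref{conc} for large $R$. They also bound, on average in time, the radius of the whole singular core, which we do not do. Their log-log theorem covers neither nonsymmetric solutions nor $d=1$. In another direction, Zhang \cite{zh} has shown that for $H^1$ data the mass measure has a limit at time $T$, whose singular part consists of finitely many atoms of mass at least $M_Q$. That statement does not involve the scale of concentration.

\medskip
\noindent{\bf Remark 3.} The mechanism is the tunnelling found in \cite{fr,lpss} and made rigorous near $Q$ in \cite{mr2}. In self-similar variables a core of width $1/\kappa$ loses mass at the rate $e^{-2\pi\kappa^2}$, so it can survive for a time $K$ only if $2\pi\kappa^2\ge(1-o(1))\log K$. We prove this for an arbitrary core, using a virial weight whose second derivative is a function of the cumulative mass. Mass coordinates are classical in gas dynamics, and weights built from the solution appear in the interaction Morawetz estimates \cite{ckstt,pv}. To isolate the core we use an almost conservation law for frequency-localized mass, in the spirit of the $I$-method of \cite{crsw,tz} and of the induction on frequency in Dodson's long-time Strichartz estimates.

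\medskip
\noindent{\bf Remark 4.} Two questions are left open. We do not prove that $\limsup$ can be replaced by $\liminf$ in Theorem \ref{main}. We also do not prove \eqref{conc} for the remaining $R$ in the second alternative, where strictly more than $M_Q$ concentrates at the scale $\lambda(t)$.

\medskip
We write $A\lesssim B$ for $A\le CB$, $\|\cdot\|_p$ for the norm of $L^p(\R)$, and $F(u)=|u|^4u$. Fix a smooth even $\varphi$, nonincreasing on $[0,\infty)$, equal to $1$ on $[-1,1]$ and supported in $[-2,2]$. The operator $P_{\le\nu}$ has symbol $\varphi(\xi/\nu)$. The Fourier transform is unitary.

\section{Linear and Bilinear Estimates}

For a time interval $J$ let
\[
\|f\|_{X(J)}=\|f\|_{L^\infty_tL^2_x}+\|(i\partial_t+\partial_x^2)f\|_{L^1_tL^2_x},
\]
with all norms taken over $J\times\R$. Bounded Fourier multipliers are bounded on $X(J)$. The Strichartz estimates \cite{caz} give
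\begin{equation}\label{str}
\|f\|_{L^4_tL^\infty_x}+\|f\|_{L^6_{t,x}}\lesssim\|f\|_{X(J)} .
\end{equation}
For a solution of \eqref{nls} they also give $\|u\|_{L^4_tL^\infty_x}\lesssim M^{1/2}+\|u\|_{L^6_{t,x}}^5$. Since $\|F(u)\|_2\le M^{1/2}\|u\|_\infty^4$, we get
\begin{equation}\label{xb}
\|u\|_{L^6(J\times\R)}^6\le B\quad\Longrightarrow\quad\|u\|_{X(J)}\le C(M,B).
\end{equation}

The next estimate is a standard consequence of the identity of Ozawa and Tsutsumi \cite{ot}.

\begin{lemma}\label{bil}
For a bounded symbol $b$ let
\[
\mathcal B(f,g)(x)=\frac1{2\pi}\iint e^{ix(\xi_1-\xi_2)}b(\xi_1,\xi_2)\hat f(\xi_1)\overline{\hat g(\xi_2)}\,d\xi_1d\xi_2 .
\]
If $|b|^2\lesssim|\xi_1-\xi_2|/\nu$, then $\|\mathcal B(f,g)\|_{L^2(J\times\R)}\lesssim\nu^{-1/2}\|f\|_{X(J)}\|g\|_{X(J)}$.
\end{lemma}

\begin{proof}
The map $(\xi_1,\xi_2)\mapsto(\xi_1-\xi_2,\xi_1^2-\xi_2^2)$ is injective off the diagonal and has Jacobian $2|\xi_1-\xi_2|$. So Plancherel's theorem in $(t,x)$ gives the claim for free solutions. The general case follows from Duhamel's formula and Minkowski's inequality.
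\end{proof}

It follows that very high frequencies hardly affect low ones.

\begin{lemma}\label{hh}
If $\nu'\ge100\nu$, then
\[
\big\|P_{\le\nu}\big(F(u)-F(P_{\le\nu'}u)\big)\big\|_{L^1_tL^2_x}\lesssim(\nu/\nu')^{1/2}\|u\|_{X(J)}^5 .
\]
\end{lemma}

\begin{proof}
Let $\|u\|_{X(J)}=1$, $u_1=P_{\le\nu'}u$ and $u_2=P_{\le\nu'/4}u$. Then
\[
F(u)-F(u_1)=(|u|^4-|u_1|^4)u_2+|u|^4(u-u_2)-|u_1|^4(u_1-u_2).
\]
By Bernstein's inequality it is enough to bound each term by $\nu'^{-1/2}$ in $L^1_{t,x}$, modulo functions annihilated by $P_{\le\nu}$. The first term is at most $C|(u-u_1)\bar u_2|(|u|+|u_1|)^3$, so Lemma \ref{bil} and \eqref{str} apply. For the second, put $A=P_{\le\nu'/40}|u|^2$. Then $P_{\le\nu}(A^2(u-u_2))=0$. What remains is
\[
(|u|^2-A)\cdot(|u|^2+A)(u-u_2).
\]
In $L^2_{t,x}$ the first factor is $O(\nu'^{-1/2})$ by Lemma \ref{bil}, and the rest is $O(1)$ by \eqref{str}. The third term is treated in the same way.
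\end{proof}

\section{Mass coordinates and the proofs of Theorems \ref{main} and \ref{rate}}

By scaling we take $T=1$. This changes $\lambda$ by a factor $1+o(1)$, which does not affect the theorems. For a center $x_0$ to be chosen, put
\[
t_s=1-e^{-s},\qquad v(s,y)=e^{-s/4}u(t_s,x_0+e^{-s/2}y).
\]
Then $\|v\|_6^6\,ds=\|u\|_6^6\,dt$, and
\begin{equation}\label{veq}
iv_s+v_{yy}+i\mathcal Av+F(v)=0,\qquad \mathcal A=\tfrac14+\tfrac12y\partial_y .
\end{equation}

Fix $B>0$ and $0<\e<10^{-4}$. For a large integer $K$ set
\[
\tau=K^{-\e},\qquad D=K^{20\e},\qquad N=D^3,\qquad \kappa^2=\frac{\log K}{2\pi}.
\]
Implicit constants may depend on $u$, $B$ and $\e$, but not on $K$, and $o(1)$ refers to $K\to\infty$. The letter $C_0$ denotes absolute constants. We shall see that a counterexample to either theorem satisfies
\begin{equation}\label{tame}
\int_s^{s+\tau}\|v(s')\|_6^6\,ds'\le B\qquad\text{for }0\le s\le K-\tau .
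\end{equation}

The first proposition cuts out of such a solution a core that is almost isolated. We write $\av{\,\cdot\,}$ for the average over $s\in I$.

\begin{proposition}\label{core}
Suppose that $K$ is large and \eqref{tame} holds. Then there are a center $x_0$, an interval $I\subset[K/2,K]$ of length $\lceil N^4\rceil$, and a function $w$, absolutely continuous from $I$ into every $H^n$, such that:
\begin{enumerate}
\item[(a)] $iw_s+w_{yy}+\frac{y^2}{16}w+|w|^4w=G$, where $\av{\|G\|_2}\lesssim NK^{-1/2}$;
\item[(b)] $w(s)$ is supported in $[-N,N]$, $\|\partial_y^nw(s)\|_2\lesssim_nN^n$ for all $n\ge0$, and $\sup_I\|w\|_2\gtrsim1$;
\item[(c)] $|w(s)|\le\Phi*|v(s)|$, where $\Phi\ge0$ and $\int\Phi\le1+\e$.
\end{enumerate}
\end{proposition}

The second says that an almost isolated core is narrow. Let $\rho=|w|^2$, $j=2\Im(\bar ww_y)$, and
\[
m=\int_y^\infty\rho\,dy',\qquad p=\int_y^\infty j\,dy',\qquad Y=\int_y^\infty y'\rho\,dy' .
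\]

\begin{proposition}\label{vir}
If $w$ satisfies {\rm(a)} and {\rm(b)} and $K$ is large, then
\begin{gather}
\big|\av{4\|w_y\|_2^2+\tfrac14\|yw\|_2^2-\tfrac43\|w\|_6^6}\big|\le1,\label{v1}\\
\av{\|w\|_6^6}\ge(1-C_0\e)\kappa^2\|Q\|_6^6,\label{v2}\\
\av{\sup_y\,(p^2+\rho^2+\tfrac14Y^2)}\ge(1-C_0\e)\,3\kappa^2 .\label{v3}
\end{gather}
\end{proposition}

We first deduce the theorems, and prove the two propositions afterwards.

\begin{proof}[Proof of Theorem \ref{rate}]
Suppose that the expression in \eqref{rate6} is at most $c<\|Q\|_6^6$ for all $t$ near $1$. In the variable $s$, the interval $[t,t+L\lambda(t)^2]$ has length $(1+o(1))2\pi L/\log s$. Hence \eqref{tame} holds for all large $K$, with a fixed $B$. Covering $I$ by consecutive intervals of this kind and using (c), we get
\[
\av{\|w\|_6^6}\le(1+\e)^6(c+o(1))\kappa^2 .
\]
For small $\e$ this contradicts \eqref{v2}.

If \eqref{rate1} fails, there are $c<\|Q'\|_2^2$ and arbitrarily large $K$ such that $\|v_y\|_2^2\le c\kappa^2$ on $[0,K]$. Conservation of energy gives $\|v\|_6^6\le3c\kappa^2+O(1)$ there. So \eqref{tame} holds with $B=1$, and \eqref{v2} is contradicted again, because $3c<\|Q\|_6^6$.
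\end{proof}

For Theorem \ref{main} we need two lemmas on the concentration function. The first is a local form of Dodson's theorem, obtained by the method of \cite{ke}.

\begin{lemma}\label{dod}
Given $M$ and $\alpha<M_Q$, there are $B$ and $R_1$ with the following property. If a solution of mass at most $M$ on a compact interval $J$ satisfies $\Cn(u(t),R_1|J|^{1/2})\le\alpha$ for all $t\in J$, then $\|u\|_{L^6(J\times\R)}^6\le B$.
\end{lemma}

\begin{proof}
By \cite{do} (see also \cite{tvz}) and the small data theory, solutions $U$ of mass at most $\alpha$ are global and satisfy $\|U\|_{L^6(\R^2)}^6\le C_\alpha\|U\|_2^2$. Put $B=C_\alpha M+1$. Suppose that no $R_1$ works. After shortening and rescaling the intervals, we get solutions $u_n$ on $[0,1]$ with $\|u_n\|_{L^6_{t,x}}^6=B$ and $\Cn(u_n(t),n)\le\alpha$.

We use the nonlinear profile decomposition \cite{ck,ke}. Along a subsequence there are $\phi^j\in L^2$ with $\sum\|\phi^j\|_2^2\le M$, and images $u_n^j$ of $u_n$ under translations, Galilean boosts and scalings, defined on intervals $[a_n^j,b_n^j]$, such that
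\[
e^{-ia_n^j\partial_x^2}u_n^j(a_n^j)\rightharpoonup\phi^j,\qquad a_n^j\to a^j,\quad b_n^j\to b^j\quad\text{in }[-\infty,\infty].
\]
Let $U^j$ be the solution with $\|U^j(a_n^j)-e^{ia_n^j\partial_x^2}\phi^j\|_2\to0$. The decomposition gives
\begin{equation}\label{prof}
\limsup_n\|u_n\|_{L^6_{t,x}}^6\le\sum_j\limsup_n\|U^j\|^6_{L^6([a_n^j,b_n^j]\times\R)},
\end{equation}
provided each term on the right is finite.

If $a^j=b^j$, the $j$th term vanishes. If $a^j<b^j$, the length scale $(b_n^j-a_n^j)^{-1/2}$ of the profile is bounded. So for $t\in(a^j,b^j)$ every weak limit of $u_n^j(t)$ has mass at most $\alpha$. Pairing Duhamel's formula for $u_n^j$ with $e^{it\partial_x^2}\phi^j$ gives
\[
\|\phi^j\|_2^2\le\alpha^{1/2}\|\phi^j\|_2+B^{5/6}\|e^{it'\partial_x^2}\phi^j\|_{L^6((a^j,t)\times\R)} .
\]
Letting $t\downarrow a^j$ we find $\|\phi^j\|_2^2\le\alpha$. Now \eqref{prof} gives $B\le C_\alpha M$, a contradiction.
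\end{proof}

\begin{lemma}\label{lgn}
For $h,R>0$ and $f\in H^1$,
\[
\|f\|_6^6\le3M_Q^{-2}\,\Cn(f,R)^2\big((1+h)\|f'\|_2^2+C_hR^{-2}\|f\|_2^2\big).
\]
\end{lemma}

\begin{proof}
Take $\theta\in C_c^\infty(-1,1)$ with $0\le\theta\le1$ and $0<\int\theta^2\le(1+h)\int\theta^6$. Apply \eqref{gn} to $\theta((x-z)/R)f(x)$ and integrate in $z$. The cross term vanishes because $\int\theta\theta'=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Suppose that both alternatives fail. Since $\mm$ is nondecreasing, this means that
\begin{equation}\label{contra}
\mm(R)\le M_Q\ \text{ for all }R,\qquad \mm(R_0)<\int_{-R_0}^{R_0}Q^2\ \text{ for some }R_0 .
\end{equation}
By the second inequality and Lemma \ref{dod}, there is $c>0$ such that the $L^6_{t,x}$ norm of $u$ on $[t,t+c\lambda(t)^2]$ stays bounded as $t\uparrow1$. Hence, for every $\e$, \eqref{tame} holds for all large $K$. Take $\e_n\to0$, and $K_n\to\infty$ so fast that both propositions apply. Let $w_n$ be the core and put
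\[
W_n(s,x)=\kappa_n^{-1/2}w_n(s,x/\kappa_n),\qquad \mathcal Y_n(s)=\tfrac14\kappa_n^{-2}\|yw_n(s)\|_2^2 .
\]
In the rest of this proof the constants do not depend on $n$.

For $s\le K_n$ we have $e^{s/2}\lambda(t_s)\ge1/\kappa_n$. So (c) and Minkowski's inequality give
\begin{equation}\label{cw}
\|W_n\|_2^2\le4M,\qquad\limsup_n\sup_s\Cn(W_n(s),R)\le\mm(R)\quad\text{for every }R .
\end{equation}
Lemma \ref{lgn} with $R=R_0$ and small $h$ gives, for large $n$,
\begin{equation}\label{coer}
E(W_n)\ge c\|\partial_xW_n\|_2^2-C .
\end{equation}
The same lemma with $R\to\infty$ and then $h\to0$ gives the following fact.
\begin{itemize}
\item[$(*)$] If $f_n$ is bounded in $H^1$ and $\limsup_n\Cn(f_n,R)\le M_Q$ for every $R$, then $\liminf_nE(f_n)\ge0$.
\end{itemize}
By \eqref{coer} and $(*)$, $E(W_n(s))\ge-o(1)$ uniformly in $s$. On the other hand \eqref{v1} says that $\av{8E(W_n)+\mathcal Y_n}\to0$. Therefore $\Delta_n=|E(W_n)|+\mathcal Y_n$ satisfies $\av{\Delta_n}\to0$.

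Let $\Theta_n=\kappa_n^{-2}\sup_y(p^2+\rho^2+\frac14Y^2)$, computed for $w_n$. By the Cauchy--Schwarz inequality and \eqref{coer},
\begin{equation}\label{theta}
\Theta_n\le\|W_n\|_\infty^4+4\|\Im(\bar W_n\partial_xW_n)\|_1^2+4M\mathcal Y_n\lesssim1+\Delta_n .
\end{equation}
So the times at which $\Delta_n>\av{\Delta_n}^{1/2}$ contribute $o(1)$ to $\av{\Theta_n}$. By \eqref{v3} there are times $s_n$ with $\Delta_n(s_n)\to0$ and $\Theta_n(s_n)\ge3-o(1)$.

The functions $f_n=W_n(s_n)$ are bounded in $H^1$, and $E(f_n)\to0$. Applying $(*)$ to $|f_n|$ we get
\[
\|\Im(\bar f_nf_n')\|_1^2\le\|f_n\|_2^2\big(2E(f_n)-2E(|f_n|)\big)\to0 .
\]
Hence $\|f_n\|_\infty^4\ge3-o(1)$ by \eqref{theta}. After a translation, a subsequence converges weakly in $H^1$ and locally uniformly to some $V$ with $|V(0)|^4\ge3=Q(0)^4$. By \eqref{cw}, $\Cn(V,R)\le\mm(R)$ for all $R$, so $\|V\|_2^2\le M_Q$.

The Brezis--Lieb lemma gives $E(f_n)=E(V)+E(f_n-V)+o(1)$. Fact $(*)$ applies to $f_n-V$, because $f_n-V\to0$ on bounded sets and $V$ has small mass outside a large one. Thus $E(V)\le0$, and $|V|$ is a translate of $\ell^{-1/2}Q(\cdot/\ell)$. The bound on $|V(0)|$ forces $\ell\le1$. Then $\mm(R_0)\ge\Cn(V,R_0)\ge\int_{-R_0}^{R_0}Q^2$, contrary to \eqref{contra}.
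\end{proof}

We now come to the main step.

\begin{proof}[Proof of Proposition \ref{vir}]
\emph{Step 1: global identities.} Equation (a) gives
\begin{align}
\rho_s&=-j_y+2\Im(\bar wG),\label{rho}\\
j_s&=-\big(4|w_y|^2-\rho_{yy}-\tfrac43\rho^3\big)_y+\tfrac14y\rho+4\Re(\bar Gw_y)-2\big(\Re\bar wG\big)_y .\label{jj}
\end{align}
Let $M_0=\sup_I\|w\|_2^2$. By \eqref{rho}, $\|w(s)\|_2^2=M_0+O(N^5K^{-1/2})$ on $I$. Integrate \eqref{jj} against $1$ and against $y$, and average over $I$. The boundary terms are $O(N^2/|I|)$ and the terms containing $G$ are $O(N^3K^{-1/2})$. Hence
\begin{equation}\label{glob}
\av{\textstyle\int y\rho\,dy}=o(1),\qquad
\mathcal T:=\av{4\|w_y\|_2^2+\tfrac14\|yw\|_2^2}=\tfrac43\av{\|w\|_6^6}+o(1).
\end{equation}
This proves \eqref{v1}. By \eqref{gn}, $\mathcal T\le(M_0/M_Q)^2\mathcal T+o(1)$. By Heisenberg's inequality, $\mathcal T\ge M_0-o(1)\gtrsim1$. Therefore
\begin{equation}\label{mass}
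\|w(s)\|_2^2\ge M_Q-o(1)\quad\text{on }I .
\end{equation}

\emph{Step 2: the identity in mass coordinates.} Integrating \eqref{rho} and \eqref{jj} over $(y,\infty)$ gives
\[
m_s=j+\mathcal R_1,\qquad p_s=4|w_y|^2-\rho_{yy}-\tfrac43\rho^3+\tfrac14Y+\mathcal R_2,
\]
where $\mathcal R_1=2\Im\int_y^\infty\bar wG$ and $\mathcal R_2=4\Re\int_y^\infty\bar Gw_y+2\Re(\bar wG)$.

Let $f$ be smooth and supported in $(0,M_Q/2)$. By \eqref{mass}, $f(m)$ vanishes for $|y|\ge N$. Since $m_y=-\rho$, $p_y=-j$ and $Y_y=-y\rho$, integration by parts in $y$ gives
\begin{gather*}
\int f'(m)jp=-\frac12\int f''(m)p^2\rho,\qquad
-\int f(m)\rho_{yy}=-\frac12\int f''(m)\rho^3,\\
\int f(m)Y=\int f(m)y^2\rho-\frac12\int f''(m)Y^2\rho,\\
0=\int f(m)\rho-\frac12\int f''(m)m^2\rho .
\end{gather*}
Put
\[
Z=(p,\rho,\tfrac12Y,m)\in\R^4,\qquad \mathcal K=4|w_y|^2+\tfrac14y^2\rho+\rho .
\]
Combining these formulas we obtain
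\begin{equation}\label{key}
\begin{split}
\frac d{ds}\int f(m)p\,dy={}&\int f(m)\big(\mathcal K-\tfrac43\rho^3\big)dy-\frac12\int f''(m)|Z|^2\rho\,dy\\
&+\int\big(f'(m)p\mathcal R_1+f(m)\mathcal R_2\big)dy .
\end{split}
\end{equation}

The point of this identity is that $j^2+\rho_y^2=4\rho|w_y|^2$, so that
\[
|Z_y|^2=\rho\,\mathcal K .
\]
For fixed $s$, the map $y\mapsto m$ carries $\rho\,dy$ to Lebesgue measure. Let $y=q(s,m)$ be its inverse, which is defined except at countably many $m$. Since $Z_y=0$ wherever $\rho=0$, we may regard $Z$ as an absolutely continuous function of $m$, with $Z_m=-Z_y/\rho$ almost everywhere. For $f\ge0$ it follows that
\begin{equation}\label{zm}
\int f|Z_m|^2dm\le\int f(m)\mathcal K\,dy .
\end{equation}
The function $q$ is decreasing in $m$, and $q_m=-1/\rho$ almost everywhere. Hence
\begin{equation}\label{quant}
-q_m\ge1/\rho\ \text{ as measures},\qquad Y\ge mq .
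\end{equation}

\emph{Step 3: a linear differential inequality.} Set $\omega=2(1+\e)/\sqrt3$ and
\[
\mu_0=\frac{N^{10}}K,\qquad\mu_1=\frac{N^{15}}K,\qquad\mu_2=\frac1{N^{2}},\qquad\mu_3=(1-\e)\frac{\pi}{2\omega}.
\]
Note that $(1+\e)\mu_3=(1-\e)M_Q/2$. Fix $\phi\in C_c^\infty(1,1+\e)$ with $\phi\ge0$ and $\int\phi=1$. For $\mu\in[\mu_0,\mu_3]$, let $\E_\mu$ denote the average over $s\in I$ and over $m=\mu x$, where $x$ has density $\phi$. Define
\[
r(\mu)=\big(\E_\mu|Z|^2\big)^{1/2}.
\]
This function is smooth, and $r\ge\mu$ because of the last component of $Z$. From $rr'=\E_\mu[xZ\cdot Z_m]$ we get
\begin{equation}\label{cs}
r'^2\le\E_\mu[x^2|Z_m|^2].
\end{equation}

We use \eqref{key} with $f(m)=\mu^{-3}m^2\phi(m/\mu)$. Then $f''(m)=\partial_\mu^2[\mu^{-1}\phi(m/\mu)]$, so $\av{\int f''|Z|^2dm}=(r^2)''$. Also $|f|\lesssim\mu^{-1}$ and $|f'|\lesssim\mu^{-2}$.

To bound the errors, consider a point $y$ with $m\le2\mu$. Interpolation on the half-line $(y,\infty)$, with a fixed $n\ge1/\e$, gives
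\[
\|w_y\|_{L^2(y,\infty)}\lesssim\mu^{\frac12-\frac1{2n}}\|\partial_y^nw\|_2^{1/n}\lesssim N^2\mu^{1/2},
\]
since $\mu\ge1/K$. Hence $|Z|\lesssim N^2\mu$ at such points. It follows that $|\int f(m)p\,dy|\lesssim N^3$, and that the last integral in \eqref{key} is $O(N^3\mu^{-1/2}\|G\|_2)$. After averaging over $I$, both contribute $O(1/N)$, because $|I|\ge N^4$ and $\mu\ge\mu_0$. With \eqref{zm} we get
\[
rr''+r'^2\ge\E_\mu[x^2|Z_m|^2]-\tfrac43\E_\mu[x^2\rho^2]-C/N .
\]
By \eqref{cs} and $r\ge\mu$,
\begin{equation}\label{ode}
r''+\omega^2r\ge-\frac C{N\mu}\qquad\text{on }[\mu_0,\mu_3].
\end{equation}

We compare $r$ with $b(\mu)=\omega^{-1}\sin\omega\mu$, which satisfies $2\mu/\pi\le b\le\mu$ on this range. The bound on $|Z|$ gives $r\lesssim N^2\mu$ and $|(r^2)'|\lesssim N^4\mu$, so $|r'|\lesssim N^4$. Thus the Wronskian $r'b-rb'$ is $O(N^4\mu_0)$ at $\mu_0$. By \eqref{ode} its derivative is at least $-C/N$. Therefore
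\begin{equation}\label{wr}
r'b-rb'\ge-\frac{C\mu}N,\qquad\Big(\frac rb\Big)'\ge-\frac C{N\mu}\qquad\text{on }[\mu_1,\mu_3].
\end{equation}
Define $A$ by $2A=\max_{[\mu_1,\mu_2]}r(\mu)/\mu$. At the maximum point $r/b\ge2A$. By \eqref{wr}, $r/b$ then decreases by at most $CN^{-1}\log K=o(1)$. Using the first part of \eqref{wr} once more, we conclude that
\begin{equation}\label{sturm}
r\ge(2A-o(1))\frac{\sin\omega\mu}\omega,\qquad r'\ge2A\cos\omega\mu-o(1)\qquad\text{on }[\mu_2,\mu_3].
\end{equation}

\emph{Step 4: tunnelling.} We claim that
\begin{equation}\label{tun}
A\ge(1-C_0\e)\kappa .
\end{equation}
The mean position $\bar q(\mu)=\E_\mu q$ is smooth and decreasing. For $\mu\in[\mu_1,\mu_2]$, Jensen's inequality and $m\ge\mu$ give
\[
\big(\E_\mu[\rho/m]\big)^2+\tfrac14\big(\E_\mu[Y/m]\big)^2\le r^2/\mu^2\le4A^2 .
\]
By \eqref{quant}, $\E_\mu[Y/m]\ge\bar q$ and $-\mu\bar q'\ge\E_\mu[m/\rho]\ge1/\E_\mu[\rho/m]$. Hence $\bar q\le4A$, and
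\begin{equation}\label{wkb}
\frac1\mu\le-\bar q'\sqrt{4A^2-\tfrac14\bar q_+^2}\qquad\text{on }[\mu_1,\mu_2].
\end{equation}
We also need a lower bound for $\bar q(\mu_2)$. Splitting the line at $q(s,m)$ gives
\[
\int y\rho\,dy\le mN+(\|w\|_2^2-m)q\le M_0q+2mN+O(N^6K^{-1/2}).
\]
Averaging and using \eqref{glob}, we get $\bar q(\mu_2)\ge-1$. Now integrate \eqref{wkb}:
\[
(1-1020\e)\log K=\log\frac{\mu_2}{\mu_1}\le2A+\int_0^{4A}\sqrt{4A^2-\tfrac14q^2}\,dq=2A+2\pi A^2 .
\]
This proves \eqref{tun}.

\emph{Step 5: conclusion.} By \eqref{sturm} and \eqref{tun}, $r(\mu_3)^2\ge(1-C_0\e)3\kappa^2$. Since $m\lesssim1$, this gives \eqref{v3}.

Next, $\int_0^{\pi/2\omega}4\cos^2\omega\mu\,d\mu=M_Q/(1+\e)$. So \eqref{sturm}, \eqref{cs} and \eqref{zm} give
\[
(1-C_0\e)\kappa^2M_Q\le\int_{\mu_2}^{\mu_3}r'^2d\mu\le(1+\e)\Big\langle\int_{\{m\le(1-\e)M_Q/2\}}\mathcal K\,dy\Big\rangle .
\]
The function $w(s,-y)$ satisfies the same hypotheses. Hence the same bound holds on the left half-line that carries the mass $(1-\e)M_Q/2$. By \eqref{mass} the two half-lines are disjoint. Adding the two bounds, we get
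\[
\mathcal T+M_0\ge(1-C_0\e)\,2\kappa^2M_Q .
\]
Now \eqref{v2} follows from \eqref{glob} and $\|Q\|_6^6=\frac32M_Q$.
\end{proof}

It remains to prove Proposition \ref{core}. From now on we assume \eqref{tame}. The $s$-length of $[t_a,t_b]$ is $b-a$. We call a subinterval of $[0,t_K]$ \emph{short} if its $s$-length is at most $\tau$. By \eqref{xb}, $\|u\|_{X(J)}\lesssim1$ on short intervals. Put
\[
g(t)=\|u(t)\|_\infty,\qquad\Lambda(t)=\tau^{-7}(1-t)^{-1/4}.
\]
For rough data $g$ need not be bounded by $\Lambda$, but the exceptional times are negligible.

\begin{lemma}\label{amp}
We have $\int_0^{t_K}g^4\mathbf 1_{\{g>\Lambda\}}\,dt=o(1)$.
\end{lemma}

\begin{proof}
Let $g_0(t)=\|e^{it\partial_x^2}u_0\|_\infty$, which lies in $L^4(\R)$. Since $\|F(u)\|_1\le Mg^3$, the dispersive estimate gives
\begin{equation}\label{volt}
g(t)\le g_0(t)+C\int_0^t(t-t')^{-1/2}g(t')^3dt' .
\end{equation}
The kernel maps $L^{4/3}$ to $L^4$, by the Hardy--Littlewood--Sobolev inequality. We set $g=0$ for $t<0$.

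Suppose that $\|g\|_{L^4}\le\eta$ on all subintervals of $[0,t_K]$ of $s$-length $\tau_1\le1$. Then for $t\le t_K$ and $\ell>0$,
\begin{equation}\label{far}
\int_{t'<t-\ell}(t-t')^{-1/2}g(t')^3dt'\lesssim\eta^3\big(\ell^{-1/4}+\tau_1^{-1}(1-t)^{-1/4}\big).
\end{equation}
Indeed, H\"older's inequality on the range $t-t'\le\tau_1(1-t)$ gives the first term. Split the remaining range into pieces of $s$-length one. On the $i$th piece $\|g\|_{L^4}^3\lesssim\eta^3\tau_1^{-3/4}$ and $t-t'\gtrsim\tau_1e^i(1-t)$. H\"older's inequality and summation in $i$ give the second term.

We first show that $\|g\|_{L^4}=o(1)$ uniformly on intervals of $s$-length $\tau^6$. Fix a large integer $n$ and a time $t\le t_K$. Let
\[
J_i=[t-2n^i\tau^6(1-t),\,t]\cap[0,t_K],\qquad0\le i\le n .
\]
These intervals are short when $K$ is large, so $\int_{J_{i+1}\setminus J_i}g^4\lesssim1/n$ for some $i<n$. We estimate \eqref{volt} in $L^4(J_i)$. The term $g_0$ contributes $o(1)$, and the times $t'\in J_{i+1}\setminus J_i$ contribute $O(n^{-3/4})$. By \eqref{far} with $\tau_1=\tau$, the earlier times contribute $O(n^{-1/4})+o(1)$. So on every initial segment $J$ of $J_i$,
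\[
\|g\|_{L^4(J)}\lesssim n^{-1/4}+o(1)+\|g\|_{L^4(J)}^3 .
\]
A continuity argument gives $\|g\|_{L^4(J_0)}\lesssim n^{-1/4}+o(1)$. As $n$ is arbitrary, the claim follows.

Now fix a small $\eta>0$. Use \eqref{far} with $\tau_1=\tau^6$ and $\ell=\eta^4\Lambda(t)^{-4}$. The times $t'<t-\ell$ contribute $O(\eta^2\Lambda(t))$ to \eqref{volt}. So do the times $t'\in[t-\ell,t]$ with $g(t')\le\Lambda(t')$, because $\Lambda$ is increasing. Therefore $h=g\mathbf 1_{\{g>\Lambda\}}$ satisfies
\[
h(t)\le2g_0\mathbf 1_{\{g_0>\Lambda/4\}}(t)+C\int_{t-\ell}^t(t-t')^{-1/2}h(t')^3dt' .
\]
Divide $[0,t_K]$ into intervals $J$ of $s$-length $\tau^6$, and let $J^-$ be the one before $J$. Then
\[
\int_Jh^4\lesssim\int_Jg_0^4\mathbf 1_{\{g_0>\Lambda/4\}}+\eta^8\int_{J\cup J^-}h^4 .
\]
Sum over $J$ and absorb the last term. The lemma follows, since $g_0\in L^4$ and $\Lambda\ge\tau^{-7}\to\infty$.
\end{proof}

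The next lemma says that, at most times, almost no mass lies just above the frequency of the core. For an integer $0\le k<K$ let
\begin{gather*}
\mathcal M_k(\mu,\nu)=\sup_{t\le t_{k+1}}\int_{\mu\le|\xi|\le\nu}|\hat u(t,\xi)|^2d\xi,\\
\delta_k^2=\mathcal M_k\big(\tfrac1{100}De^{k/2},K^{100}e^{k/2}\big)+K^{-20}.
\end{gather*}

\begin{lemma}\label{freq}
We have $\sum_{k<K}\delta_k^2\lesssim(\log K)^2$. Moreover $\mathcal M_k(De^{k/2},\infty)=o(1)$ uniformly in $k$.
\end{lemma}

\begin{proof}
Let $\tau^{-18}e^{k/2}\le\mu\le\nu\le\infty$, and let $a$ be the multiplier with symbol $\varphi(\xi/\nu)-\varphi(2\xi/\mu)$. It is bounded on every $L^p$, uniformly in $\mu$ and $\nu$. Put
\[
\mathcal N(f_1,\dots,f_6)=i\int\big(f_1\overline{af_2}-(af_1)\bar f_2\big)f_3\bar f_4f_5\bar f_6\,dx .
\]
Then
\begin{equation}\label{flux}
\frac d{dt}(au,u)_{L^2}=2\Re\,(iF(u),au)_{L^2}=\mathcal N(u,\dots,u).
\end{equation}

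Suppose that two of the $f_i$ equal a function $f$, and that the other four satisfy $\|f_i(t)\|_\infty\lesssim g(t)$ and $\|f_i\|_{X(J)}\lesssim1$ on short intervals. We claim that
\begin{equation}\label{six}
\int_0^{t_{k+1}}|\mathcal N|\,dt\le o(1)\sup_J\|f\|_{X(J)}^2,
\end{equation}
uniformly in $k$, $\mu$ and $\nu$. Here $J$ ranges over the short subintervals of $[0,t_{k+1}]$.

At times when $g>\Lambda$ we use $|\mathcal N|\lesssim g^4\|f\|_2^2$ and Lemma \ref{amp}. For the other times note that $|a(\xi_1)-a(\xi_2)|^2\lesssim|\xi_1-\xi_2|/\mu$. So Lemma \ref{bil} bounds the first factor of $\mathcal N$ in $L^2(J\times\R)$, with a gain $\mu^{-1/2}$. Among $f_3,\dots,f_6$ at least one is bounded by $C\Lambda$, and we put the other three in $L^6_{t,x}$. Each short interval thus contributes $O(\mu^{-1/2}\sup_J\Lambda\,\|f\|_{X(J)}^2)$. The sum of these coefficients over a partition of $[0,t_{k+1}]$ is $O(\mu^{-1/2}\tau^{-8}e^{k/4})=O(\tau)$. This proves \eqref{six}.

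Taking $\nu=\infty$ and $f_i=u$ gives the second assertion, because $u_0\in L^2$ and $D\to\infty$.

Now let $\nu<\infty$. There are at most $K^2$ intervals in the partition. So by Lemma \ref{hh} we may replace $u$ on the right of \eqref{flux} by $P_{\le K^{50}\nu}u$, with a total error $O(K^{-23})$. Write
\[
P_{\le K^{50}\nu}u=u_{lo}+f,\qquad u_{lo}=P_{\le\mu/40}u,
\]
and expand $\mathcal N$. The terms with at most one factor $f$ vanish. Indeed $au_{lo}=0$, and $af$ has frequencies $|\xi|\ge\mu/2$, whereas a product of five factors $u_{lo}$ or $\bar u_{lo}$ has frequencies $|\xi|\le\mu/4$. To all other terms \eqref{six} applies.

To bound $\|f\|_{X(J)}$, write $f=\Pi u$ with $\Pi=P_{\le K^{50}\nu}-P_{\le\mu/40}$. Since $\Pi F(P_{\le\mu/500}u)=0$, Lemma \ref{hh} gives
\begin{align*}
\|\Pi F(u)\|_{L^1_tL^2_x}&\lesssim\|F(P_{\le K^{100}\nu}u)-F(P_{\le\mu/500}u)\|_{L^1_tL^2_x}+K^{-25}\\
&\lesssim\|g\|_{L^4(J)}^4\,\mathcal M_k(\mu/500,K^{101}\nu)^{1/2}+K^{-25}.
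\end{align*}
Altogether, with some $\beta=o(1)$ independent of $k$, $\mu$ and $\nu$,
\[
\mathcal M_k(\mu,\nu)\le\int_{\mu/2\le|\xi|\le2\nu}|\hat u_0|^2+\beta\,\mathcal M_k(\mu/500,K^{101}\nu)+K^{-20}.
\]
Start from the pair $(\mu,\nu)$ in the definition of $\delta_k$, and iterate $n=\lfloor\e\log K/\log500\rfloor$ times. The lower frequency stays above $\tau^{-18}e^{k/2}$. Also $\beta^n\le K^{-20}$ for large $K$, because $\beta\to0$. Hence
\[
\delta_k^2\lesssim\int_{e^{k/2}\le|\xi|\le K^{101(n+1)}e^{k/2}}|\hat u_0|^2+K^{-20}.
\]
Each $\xi$ lies in $O((\log K)^2)$ of these ranges, and the first assertion follows.
\end{proof}

\begin{proof}[Proof of Proposition \ref{core}]
\emph{Step 1: frequency cutoff.} Choose a real even $\tilde\varphi\in C_c^\infty$, equal to $1$ on $[-1,1]$, whose convolution kernel has $L^1$ norm at most $1+\e$. For example, let $\varphi_0\in C_c^\infty$ be even, with a nonnegative kernel and $\varphi_0(0)=1$. Then $\varphi_0(\cdot/L)+\varphi\,(1-\varphi_0(\cdot/L))$ works for large $L$.

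Let $\tilde P$ have symbol $\tilde\varphi(\xi/D)$, and put $v_1=\tilde Pv$ and $v_{lo}=P_{\le D/100}v$. By \eqref{veq},
\begin{gather*}
i\partial_sv_1+\partial_y^2v_1+i\mathcal Av_1+F(v_1)=G_1,\\
G_1=i[\mathcal A,\tilde P]v+F(v_1)-\tilde PF(v).
\end{gather*}
We claim that on $[k,k+1]$, for any center $x_0$,
\begin{equation}\label{g1}
\|G_1\|_{L^1_sL^2_y}\lesssim D\delta_k,\qquad\|P_{\le D/10}G_1\|_{L^1_sL^2_y}\lesssim D\delta_k^2 .
\end{equation}
The commutator is a bounded multiplier supported in $D\le|\xi|\lesssim D$, so it satisfies both bounds. Let $v_2$ be $P_{\le K^{99}e^{k/2}}u$, written in the variables $(s,y)$. By Lemma \ref{hh} we may replace $\tilde PF(v)$ by $\tilde PF(v_2)$, with an error $O(K^{-20})$. We have
\[
\|v_1-v_{lo}\|_2+\|v_2-v_{lo}\|_2\lesssim\delta_k,\qquad\int_k^{k+1}\|v\|_\infty^4ds\lesssim\tau^{-1}.
\]
Since $\tilde PF(v_{lo})=F(v_{lo})$, the first bound in \eqref{g1} follows.

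For the second bound, write $F(v_2)-F(v_1)$ as a sum of quintic terms, each containing $v_2-v_1$ or its conjugate. This factor has frequencies $|\xi|\ge D$. Split each of the other four factors into $v_{lo}$ and a remainder. The term with four factors $v_{lo}$ is annihilated by $P_{\le D/10}$. Every other term has $L^1_y$ norm $O(\delta_k^2\|v\|_\infty^3)$, and Bernstein's inequality completes the proof of \eqref{g1}.

By Lemma \ref{freq} there are integers $k_1<k_2$ in $[K/2,K]$ such that
\begin{equation}\label{stretch}
k_2-k_1=\lfloor K/D^2\rfloor,\qquad D\sum_{k_1\le k<k_2}\delta_k^2\lesssim\frac{(\log K)^2}D=o(1).
\end{equation}

\emph{Step 2: choice of the center.} The solution of \eqref{nls} with data $v(k_2)$ blows up at time $1$. By the local theory, $\|e^{it\partial_y^2}v(k_2)\|_{L^6([0,1]\times\R)}\gtrsim1$. By the second part of Lemma \ref{freq}, the same bound holds for $z=e^{it\partial_y^2}v_1(k_2)$.

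Take a smooth partition of unity $\theta_n=\theta(y/D^2-n)$, with $\theta$ supported in $[-1,1]$. Since $\|z_y\|_2\lesssim D$, \eqref{str} gives $\|\theta_nz\|_{L^6_{t,y}}\lesssim\|\theta_nv_1(k_2)\|_2+c_n$, where $\sum c_n^2\lesssim D^{-2}$. Summing the sixth powers,
\[
1\lesssim\sup_n\|\theta_nv_1(k_2)\|_2^4+o(1).
\]
So we can choose $x_0$ in such a way that
\begin{equation}\label{center}
\int_{|y|\le D^2}|v_1(k_2)|^2dy\gtrsim1 .
\end{equation}

\emph{Step 3: the outgoing flux.} Let $\psi_0$ be smooth and even, with values in $[0,1]$ and support in $1\le|y|\le4$, equal to $1$ on $[2,3]$ and nonincreasing on $[2,4]$. Put
\[
\psi(y)=\psi_0(y/D^2),\qquad\chi(y)=\int_{|y|/D^2}^\infty\psi_0^2 .
\]
The Fourier transforms of $\psi$ and $\chi$ are smaller than any power of $1/K$ in every weighted $L^1$ norm over $|\xi|\ge1$. Therefore
\begin{equation}\label{band}
\|(\psi v_1)_y\|_2\lesssim D\|\psi v_1\|_2+K^{-20},\qquad
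\|(1-P_{\le D/10})(\chi v_{lo})\|_2\lesssim K^{-20}.
\end{equation}
The equation for $v_1$ gives
\[
\frac d{ds}\int\chi|v_1|^2=\int\chi'\Big(\frac y2|v_1|^2+2\Im(\bar v_1\partial_yv_1)\Big)+2\Im\int\chi\bar v_1G_1 .
\]
Here $\chi'=-D^{-2}\operatorname{sgn}(y)\psi^2$. So by \eqref{band} the first integral on the right is at most
\[
-\tfrac12\|\psi v_1\|_2^2+2D^{-2}\|\psi v_1\|_2\|(\psi v_1)_y\|_2\le-\tfrac13\|\psi v_1\|_2^2+K^{-20}.
\]
In the second integral write $v_1=v_{lo}+(v_1-v_{lo})$. By \eqref{g1} and \eqref{band}, its norm in $L^1(k,k+1)$ is $O(D\delta_k^2)$. Using \eqref{stretch}, we obtain for $k_1\le s\le k_2$
\[
\int\chi|v_1(k_2)|^2+\frac13\int_s^{k_2}\|\psi v_1\|_2^2\,ds'\le\int\chi|v_1(s)|^2+o(1).
\]
With \eqref{center} this gives
\begin{equation}\label{mono}
\inf_{[k_1,k_2]}\int\chi|v_1|^2dy\gtrsim1,\qquad\int_{k_1}^{k_2}\|\psi v_1\|_2^2\,ds\lesssim1 .
\end{equation}
Hence there is an interval $I\subset[k_1,k_2]$, with integer endpoints and length $\lceil N^4\rceil$, on which
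\begin{equation}\label{block}
\av{\|\psi v_1\|_2^2+\delta_{\lfloor s\rfloor}^2}\lesssim D^2/K .
\end{equation}

\emph{Step 4: spatial cutoff.} Let $\zeta(y)=\zeta_0(y/D^2)$, where $\zeta_0$ is smooth, takes values in $[0,1]$, equals $1$ on $[-2,2]$ and is supported in $[-3,3]$. Define
\[
w=e^{iy^2/8}\zeta v_1 .
\]
Since $e^{iy^2/8}(\partial_y^2+i\mathcal A)e^{-iy^2/8}=\partial_y^2+y^2/16$, the equation in (a) holds with
\[
e^{-iy^2/8}G=\zeta G_1+\big(\zeta''+\tfrac i2y\zeta'\big)v_1+2\zeta'\partial_yv_1+(\zeta^5-\zeta)F(v_1).
\]
The last three terms are supported where $\psi=1$, and $\|v_1\|_\infty^4\lesssim D^2$. So \eqref{band} gives
\[
\|G\|_2\lesssim\|G_1\|_2+D^2\|\psi v_1\|_2+K^{-20}.
\]
By \eqref{g1} and \eqref{block}, $\av{\|G\|_2}\lesssim D^3K^{-1/2}$. This is (a).

The functions $v_1$ and $G_1$ have frequencies $O(D)$, and $\zeta$ is supported in $|y|\le3D^2$. This gives the regularity of $w$, and the support and derivative bounds in (b). Next, $\chi\le3\zeta^2+2\psi^2$, because $\psi_0$ is nonincreasing on $[2,4]$. So \eqref{mono} and \eqref{block} give $\sup_I\|w\|_2\gtrsim1$. Finally, (c) holds with $\Phi$ equal to the modulus of the kernel of $\tilde P$.
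\end{proof}

\end{document}
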